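\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tV}{\widetilde V}
\newcommand{\tM}{\widetilde M}

\title[Anosov Reeb flows on cosphere bundles]{Global leaf geometry and the classification of Anosov Reeb flows on cosphere bundles}
\author{Claude}
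\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold of dimension $n\geq 3$ and suppose that the canonical contact structure on its cosphere bundle has an Anosov Reeb flow. We prove that $M$ is aspherical, that $\pi_1(M)$ is Gromov hyperbolic with boundary an $(n-1)$-sphere, and that $\pi_1(M)$ determines the flow up to orbit equivalence. In particular, over a negatively curved manifold every Anosov Reeb flow is orbit equivalent to the geodesic flow. This removes the convexity hypothesis from the topological part of Klingenberg's theorem and extends the classification of Ghys to Reeb flows in all dimensions. The proof uses the Gromov hyperbolicity of center-unstable leaves. These leaves need not be transverse to the fibers, and we show by a degree argument that they nevertheless project onto the universal cover of $M$ by quasi-isometries. The argument applies to every transitive Anosov flow on such a sphere bundle whose free homotopy classes of periodic orbits grow subexponentially.
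\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A closed Riemannian manifold $M$ with Anosov geodesic flow has many of the topological properties of a negatively curved manifold. By a theorem of Klingenberg \cite{Kl74} it has no conjugate points and is therefore aspherical. Its fundamental group is Gromov hyperbolic \cite{Ru94}. By an argument of Gromov \cite{Gr00} this group determines the flow up to orbit equivalence. For surfaces the metric turns out to be irrelevant: Ghys \cite{Gh84} proved that every Anosov flow on a circle bundle over a closed surface is orbit equivalent, up to finite covers, to the geodesic flow of a hyperbolic metric.

In higher dimensions the known results depend on convexity. The essential step is that the weak invariant foliations are transverse to the fibers of the unit tangent bundle. This holds for geodesic flows \cite{Kl74}, \cite{Ma87} and more generally for Anosov energy levels of convex Hamiltonians \cite{PP94}. The natural class of flows without convexity consists of the Reeb flows of the canonical contact structure on the cosphere bundle $S^*M$. These are the Hamiltonian flows on fiberwise starshaped hypersurfaces in $T^*M$. Transversality fails for them, as one sees by conjugating a geodesic flow with a contactomorphism that turns the unstable bundle into the tangent space of a fiber at some point. This leaves two questions. Which manifolds $M$ carry an Anosov Reeb flow on $S^*M$? Can such a flow be different from a geodesic flow? To our knowledge the second question was open in each dimension $n\geq 3$ even for hyperbolic $M$, and it was not known whether $\pi_1(M)$ has to be hyperbolic.

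We approach these questions through the geometry of individual leaves. Butler \cite{Bu25} showed that the universal cover of a center-unstable leaf of any Anosov flow is Gromov hyperbolic, and that its boundary consists of an unstable leaf together with one additional point. For a geodesic flow such a leaf covers $M$ by transversality, and he deduced from this that $\pi_1(M)$ is hyperbolic. Our main task is to find a substitute for the covering property. We will show that each leaf has odd degree over $M$, and that although the projection may fold, it can do so only on a bounded scale.

We now state the results. Manifolds and flows are $C^\infty$ and closed manifolds are connected. A flow $f^t$ on a closed manifold $V$ is \emph{Anosov} if there is an invariant splitting $TV=E^u\oplus E^c\oplus E^s$ in which $E^c$ is spanned by the nowhere vanishing generator, $E^u$ is uniformly exponentially expanded and $E^s$ is uniformly exponentially contracted. An \emph{orbit equivalence} is a homeomorphism taking oriented orbits to oriented orbits. By a \emph{Reeb flow on $S^*M$} we always mean the Reeb flow of a contact form defining the canonical contact structure. When $\dim M\geq 3$ the fibers are simply connected and we identify $\pi_1(S^*M)$ with $\pi_1(M)$.

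\begin{thm}\label{thm:hyperbolic}
Let $M$ be a closed manifold of dimension $n\geq 3$. If there is an Anosov Reeb flow on $S^*M$, then $M$ is aspherical, $\pi_1(M)$ is Gromov hyperbolic, and the Gromov boundary of $\pi_1(M)$ is homeomorphic to $S^{n-1}$.
\end{thm}

Our second theorem says that the fundamental group is a complete invariant.

\begin{thm}\label{thm:equivalence}
Let $f_1^t$ and $f_2^t$ be Anosov Reeb flows on $S^*M_1$ and $S^*M_2$, where $M_1$ and $M_2$ are closed manifolds of dimension at least $3$. Then every isomorphism $\pi_1(M_1)\to\pi_1(M_2)$ is induced by an orbit equivalence from $f_1^t$ to $f_2^t$. In particular, if $M$ is a closed negatively curved manifold of dimension at least $3$, then every Anosov Reeb flow on $S^*M$ is orbit equivalent to the geodesic flow.
\end{thm}

Together with geometrization this answers both questions completely over orientable $3$-manifolds.

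\begin{cor}\label{cor:three}
Let $M$ be a closed orientable $3$-manifold. There is an Anosov Reeb flow on $S^*M$ if and only if $M$ admits a hyperbolic metric. Every such flow is orbit equivalent to the geodesic flow of this metric.
\end{cor}

The contact structure is used only to count periodic orbits, so we isolate the property that is needed. A \emph{closed trajectory} is a periodic orbit together with a choice of period, which need not be the least one. Let $P(T)$ be the largest number of closed trajectories of period at most $T$ that lie in a single free homotopy class. We say that the flow has \emph{subexponential homotopy classes} if
\[
\limsup_{T\to\infty}\frac{1}{T}\log P(T)=0.
\]

\begin{thm}\label{thm:general}
Let $V\to M$ be a smooth $S^{n-1}$-bundle over a closed manifold of dimension $n\geq 3$. Let $f^t$ be a transitive Anosov flow on $V$ with subexponential homotopy classes.
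\begin{enumerate}
\item We have $\dim E^u=\dim E^s=n-1$, and $M$ is aspherical.
\item Each center-unstable or center-stable leaf in the universal cover of $V$ projects onto the universal cover of $M$. These projections are quasi-isometries with uniform constants.
\item The group $\pi_1(M)$ is Gromov hyperbolic with boundary homeomorphic to $S^{n-1}$.
\item Every isomorphism between the fundamental groups of two such bundles carrying such flows is induced by an orbit equivalence.
\end{enumerate}
\end{thm}

Thus a transitive Anosov flow on the unit tangent bundle of a closed negatively curved manifold of dimension at least $3$ is either orbit equivalent to the geodesic flow or has exponentially many freely homotopic closed trajectories. We do not know whether the second alternative can occur for flows that are not Reeb flows. We also do not show that the manifolds in Theorem \ref{thm:hyperbolic} admit negatively curved metrics.

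\begin{rem}\label{rem:literature}
The closest earlier work on Reeb flows in higher dimensions is that of Macarini and Paternain \cite{MP12}. They observed that the differential in positive equivariant symplectic homology vanishes for Anosov Reeb flows and derived obstructions to the existence of such flows. Our orbit count in Section \ref{sec:reeb} is based on their observation. On closed $3$-manifolds, Barthelm\'e and Mann \cite{BM24} proved that Anosov Reeb flows of the same contact structure are orbit equivalent, and Barthelm\'e and Fenley \cite{BF17} bounded the growth of free homotopy classes of closed trajectories. Those arguments, like that of Ghys, use the fact that the weak foliations have codimension one. Section \ref{sec:cones} contains only results of \cite{Bu25}, for which we include short proofs. The new arguments are mainly in Sections \ref{sec:homotopy} and \ref{sec:degree}.
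\end{rem}

The paper is organized as follows. Section \ref{sec:cones} treats the geometry of a single leaf. In Section \ref{sec:homotopy} we show that subexponential homotopy classes force each lifted leaf to meet each small foliation box in at most one plaque. Section \ref{sec:degree} uses this to define the degree of a leaf and to prove the first three parts of Theorem \ref{thm:general}. The orbit equivalence is built in Section \ref{sec:equivalence}. Section \ref{sec:reeb}, the only place where symplectic topology appears, verifies the growth hypothesis for Reeb flows.

\section{Leaves as Cones}\label{sec:cones}

\begin{notation}
In this section $F\doteq G$ means that $|F-G|$ is bounded by a constant depending only on the parameter $a$ below. We write $(x|y)_o=\frac12(d(o,x)+d(o,y)-d(x,y))$ for the Gromov product. We refer to \cite{BH99} and \cite{BS07} for the basic theory of Gromov hyperbolic spaces.
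\end{notation}

The following is the definition of \cite{Bu25}, except that the metric is only required to be continuous.

\begin{defn}\label{defn:cone}
An \emph{expanding cone} is a product $\X=\R\times W$, with $W$ a connected noncompact manifold, equipped with a complete continuous Riemannian metric with the following properties. The factors are orthogonal, the flow $f^t(s,y)=(s+t,y)$ has unit speed, and there are constants $0<a\leq A$ such that
\begin{equation}\label{expansion}
e^{at}\|v\|\leq\|Df^tv\|\leq e^{At}\|v\|
\end{equation}
for all $t\geq 0$ and all $v$ tangent to the second factor.
\end{defn}

The first coordinate $b:\X\to\R$ is the \emph{height}. It is $1$-Lipschitz, so the orbits of the flow are geodesics. We write $\W^u(x)$ for the level set of $b$ through $x$, and $d^u$ for the intrinsic distance in a level set. Let $P_tx=f^{t-b(x)}x$ be the projection to height $t$. By projecting a geodesic we see that
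\begin{equation}\label{level distance}
d^u(x,y)\leq e^{Ad(x,y)}d(x,y)\quad\text{when } b(x)=b(y).
\end{equation}
For $x,y\in\X$ we define
\[
\beta(x,y)=\sup\{t\leq\min\{b(x),b(y)\}: d^u(P_tx,P_ty)\leq 1\}.
\]
By \eqref{expansion} the set on the right is a closed half-line. The triangle inequality for $d^u$ and \eqref{expansion} give
\begin{equation}\label{ultrametric}
\beta(x,z)\geq\min\{\beta(x,y),\beta(y,z)\}-a^{-1}\log 2.
\end{equation}

\begin{lem}\label{distance formula}
For all $x,y\in\X$ we have $d(x,y)\doteq b(x)+b(y)-2\beta(x,y)$.
\end{lem}

\begin{proof}
For the upper bound, descend from $x$ to height $\beta(x,y)$, cross over in that level set, and ascend to $y$. For the lower bound let $\gamma:[0,\ell]\to\X$ be a unit speed path from $x$ to $y$. Set $t_0=\frac12(b(x)+b(y)-\ell)$ and $s_0=b(x)-t_0$. Since $b$ is $1$-Lipschitz, we have $t_0\leq\min\{b(x),b(y)\}$ and
\[
b(\gamma(s))\geq\max\{b(x)-s,\ b(y)-\ell+s\}=t_0+|s-s_0|.
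\]
For $c\geq 0$ the path $P_{t_0-c}\circ\gamma$ therefore has length at most
\[
\int_0^\ell e^{-a(c+|s-s_0|)}\,ds\leq 2a^{-1}e^{-ac}.
\]
Choose $c=c(a)$ so that this is at most $1$. Then $\beta(x,y)\geq t_0-c$, which means that $\ell\geq b(x)+b(y)-2\beta(x,y)-2c$.
\end{proof}

\begin{prop}[\cite{Bu25}]\label{cone boundary}
An expanding cone $\X$ is Gromov hyperbolic. All backward orbits converge to the same point $\ast\in\p\X$. For each $o\in\X$, the map sending $y\in\W^u(o)$ to the endpoint $y^+$ of its forward orbit extends to a homeomorphism from the one-point compactification of $\W^u(o)$ onto $\p\X$ that sends $\infty$ to $\ast$.
\end{prop}

\begin{proof}
For any four points, \eqref{ultrametric} and the Tetrahedron Lemma \cite[Lemma 2.1.4]{BS07} show that the two smallest of the sums
\[
\beta(x,y)+\beta(z,w),\qquad \beta(x,z)+\beta(y,w),\qquad \beta(x,w)+\beta(y,z)
\]
differ by at most $2a^{-1}\log 2$. By Lemma \ref{distance formula} this gives the four point condition for $d$, so $\X$ is hyperbolic. Backward orbits are asymptotic by \eqref{expansion}.

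Normalize $b(o)=0$. Then $\beta(o,\cdot)\leq 0$, and Lemma \ref{distance formula} gives
\begin{equation}\label{product formula}
(x|y)_o\doteq\beta(x,y)-\beta(o,x)-\beta(o,y).
\end{equation}
Let $x_j$ converge to $\zeta\in\p\X$. If $\beta(o,x_j)\to-\infty$, then
\[
(x_j|f^{-j}o)_o\doteq\min\{j,-\beta(o,x_j)\}\to\infty,
\]
so $\zeta=\ast$. Otherwise we can pass to a subsequence along which $\beta(o,x_j)$ is bounded. Then $\beta(x_i,x_j)\to\infty$ by \eqref{product formula}, so the points $P_0x_j$ form a Cauchy sequence in $\W^u(o)$. Their limit $y$ satisfies $\beta(x_j,f^jy)\to\infty$, and hence $\zeta=y^+$. This proves surjectivity.

For $y,z\in\W^u(o)$ put $B(y,z)=\sup\{t: d^u(f^ty,f^tz)\leq 1\}$, so that $e^{-aB}$ is the Hamenst\"adt metric \cite{Ha89}. Put $B_0(y)=\min\{0,B(o,y)\}$. Passing to the limit in \eqref{product formula} gives
\[
(y^+|z^+)_o\doteq B(y,z)-B_0(y)-B_0(z),\qquad (y^+|\ast)_o\doteq -B_0(y).
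\]
These quantities are finite for $y\neq z$, so the map is injective. The first tends to infinity as $z\to y$. The second tends to infinity as $y$ leaves compact subsets of $\W^u(o)$. Thus we have a continuous bijection between compact Hausdorff spaces.
\end{proof}

\section{Homotopic Trajectories}\label{sec:homotopy}

Throughout this section $f^t$ is a transitive Anosov flow with subexponential homotopy classes on an arbitrary closed manifold $V$. We fix a smooth Riemannian metric for which the flow has unit speed, with distance $d_V$. We write $\tV$ for the universal cover, $d$ for its distance and $\Gamma$ for the deck group. The symbols $\W^u,\W^s,\W^{cu},\W^{cs}$ denote the invariant foliations \emph{lifted to $\tV$}. The word \emph{leaf}, when used alone, means a leaf of $\W^{cu}$. All of our hypotheses are preserved by reversing time.

We use the following standard facts \cite{FH19}. The leaves of the four foliations are smooth and vary continuously in the $C^\infty$ topology. The stable and unstable leaves are diffeomorphic to Euclidean spaces. By transitivity $\Gamma L$ is dense in $\tV$ for every leaf $L$. We will also need the shadowing theorem for periodic chains.

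\begin{thm}[{\cite[Section 2]{Bo72}, \cite[Chapter 5]{FH19}}]\label{shadowing}
For every $\e>0$ there are $0<\eta<\e$ and $T_0>0$ with the following property. Suppose that $p_i\in V$ and $T_i\geq T_0$, for $i\in\Z/m$, satisfy $d_V(f^{T_i}p_i,p_{i+1})<\eta$. Then there are $z\in V$ and times $0=t_0<\dots<t_m$ such that $f^{t_m}z=z$ and, for $0\leq i<m$,
\[
|t_{i+1}-t_i-T_i|<\e,\qquad d_V(f^{t_i+u}z,f^up_i)<\e\quad\text{for }0\leq u\leq T_i.
\]
\end{thm}

The growth hypothesis is used only in the next lemma. The point is that two different orbit segments with nearly the same endpoints in $\tV$ can be exchanged freely inside a long closed trajectory.

\begin{lem}\label{no bigons}
For every $x\in\tV$ we have
\[
\W^u(x)\cap\W^{cs}(x)=\{x\}=\W^s(x)\cap\W^{cu}(x).
\]
\end{lem}

\begin{proof}
By time reversal it suffices to prove the first equality. Suppose that $y\neq x$ lies in $\W^u(x)\cap\W^{cs}(x)$. After flowing backward we may assume that the projections of $x$ and $y$ to $V$ are at distance $\delta>0$. We have $d(f^{-t}x,f^{-t}y)\to 0$ as $t\to\infty$, and there is $\tau\in\R$ such that $d(f^tx,f^{t+\tau}y)\to 0$ as $t\to\infty$.

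Choose $\delta_0>0$ smaller than the injectivity radius of $V$ such that $d_V(f^sz,z)\geq|s|/2$ for all $z\in V$ and $|s|\leq\delta_0$. Let $\e=\min\{\delta,\delta_0\}/100$, and take $\eta$ and $T_0$ from Theorem \ref{shadowing}. For $T>T_0+|\tau|$ sufficiently large, the orbit segments
\[
\sigma_0=f^{[-T,T]}x,\qquad\sigma_1=f^{[-T,T+\tau]}y
\]
have initial points within $\eta/2$ of each other in $\tV$, and the same is true of their terminal points. We project both segments to $V$. By transitivity there is an orbit segment $\kappa$ in $V$, of length at least $T_0$, that starts within $\eta/2$ of the end of $\sigma_0$ and ends within $\eta/2$ of the start of $\sigma_0$.

For each word $w\in\{0,1\}^k$ apply Theorem \ref{shadowing} to the periodic chain
\[
\sigma_{w_1},\kappa,\sigma_{w_2},\kappa,\dots,\sigma_{w_k},\kappa.
\]
We obtain a point $z_w$ on a closed trajectory of period at most $Ck$, with $C$ independent of $k$ and $w$. This trajectory is freely homotopic to the loop formed by closing the gaps in the chain with short geodesics. Since $\sigma_0$ and $\sigma_1$ have nearby endpoints in $\tV$, all of these loops are freely homotopic to each other.

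Suppose that $w\neq w'$ and that $z_{w'}=f^sz_w$ with $|s|\leq\e$. Let $t_i$ and $t_i'$ be the times given by the theorem for $w$ and $w'$, and put $s_i=s+t_i'-t_i$. Then $f^{t_i'}z_{w'}=f^{s_i}f^{t_i}z_w$. The points $f^{t_i}z_w$ and $f^{t_i'}z_{w'}$ are within $3\e$ of each other, because the $i$th segments of the two chains start within $\eta$ of each other. Thus $|s_i|\leq\delta_0$ implies $|s_i|\leq 6\e$. If the $i$th segments coincide then $|s_{i+1}-s_i|<2\e$. By induction $|s_i|\leq 6\e$ at the first index $i$ at which the chains differ. For this index one of the points $f^{t_i+T}z_w$ and $f^{t_i'+T}z_{w'}$ is within $\e$ of the projection of $x$, and the other is within $\e$ of the projection of $y$. They differ by the flow for time $s_i$. Hence $\delta\leq 8\e$, which is a contradiction.

A single periodic orbit of period at most $Ck$ therefore contains $z_w$ for at most $Ck/\e+1$ words $w$. We conclude that $P(Ck)\geq 2^k/(Ck/\e+1)$ for all $k$. This contradicts the growth hypothesis.
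\end{proof}

Choose a continuous norm on $E^u$ for which \eqref{expansion} holds. Extend it to $E^u\oplus E^c$ by declaring the generator to be a unit vector orthogonal to $E^u$. We write $d^{cu}$ for the resulting distance in a leaf. It is uniformly biLipschitz to the distance induced on the leaf by the smooth metric. By a \emph{box} we mean a small foliation box for $\W^{cu}$ in $\tV$ in which every plaque meets one fixed disc contained in a stable leaf. Every point has arbitrarily small neighborhoods that are boxes.

\begin{cor}\label{one plaque}
The lifted flow has no periodic orbits, and every leaf is an expanding cone with the same constants $a$ and $A$. A leaf meets each stable leaf in at most one point and each box in at most one plaque. In particular it is a closed embedded submanifold of $\tV$.
\end{cor}

\begin{proof}
Suppose that $f^\tau p=p$ with $\tau>0$, and take $x\in\W^u(p)\setminus\{p\}$. Then $f^\tau x\neq x$ because $f^\tau$ expands $\W^u(p)$, while $f^\tau x\in\W^u(x)\cap\W^{cs}(x)$. This contradicts Lemma \ref{no bigons}.

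The same lemma now shows that $f^ty\notin\W^u(y)$ for $t\neq 0$. So the surjective local diffeomorphism $\R\times\W^u(x)\to\W^{cu}(x)$ given by $(t,y)\mapsto f^ty$ is injective, and it exhibits the leaf as an expanding cone. The remaining assertions follow from the second equality in Lemma \ref{no bigons}.
\end{proof}

We will often use \emph{holonomy transport}. If $\gamma$ is a smooth path in a leaf from $x$ to $y$ and $x_j\to x$, then for large $j$ there are paths starting at $x_j$ and lying in the leaf of $x_j$ that converge to $\gamma$ in the $C^1$ topology. Let $\mathcal R\subset\tV\times\tV$ be the set of pairs of points that lie in a common leaf, with the subspace topology. We do not yet know that $\mathcal R$ is closed.

\begin{lem}\label{continuity}
On $\mathcal R$ the distance $d^{cu}(x,y)$ is locally bounded and the height difference $b(y)-b(x)$ is continuous.
\end{lem}

\begin{proof}
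Suppose that $(x_j,y_j)\to(x,y)$ in $\mathcal R$, and transport a path from $x$ to $y$ to paths starting at $x_j$. Their endpoints $y_j'$ converge to $y$. By Corollary \ref{one plaque}, $y_j$ and $y_j'$ eventually lie in the same plaque of a box around $y$, so $d^{cu}(y_j,y_j')\to 0$. This gives local boundedness. Continuity follows because the height difference is the integral along these paths of the continuous leafwise $1$-form that vanishes on $E^u$ and equals $1$ on the generator.
\end{proof}

\section{The Degree of a Leaf}\label{sec:degree}

We keep the assumptions of Section \ref{sec:homotopy} and put $k=\dim E^s$. For $p\in\tV$ let $U_p$ be the union of all leaves that meet $\W^s(p)$. By Corollary \ref{one plaque} there is a well-defined retraction $r:U_p\to\W^s(p)$ sending a point to the intersection of its leaf with $\W^s(p)$. Holonomy transport shows that $U_p$ is open and that $r$ is continuous, where $\W^s(p)\cong\R^k$ has its manifold topology.

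\begin{lem}\label{retraction}
For each open set $O\subset\W^s(p)$ the inclusion $O\to r^{-1}(O)$ induces isomorphisms in homology.
\end{lem}

\begin{proof}
The induced maps are injective because $r$ is a left inverse. For surjectivity it suffices to deform any compact set $K\subset r^{-1}(O)$ into $O$ by a homotopy that keeps each point in its own leaf.

The function $z\mapsto b(r(z))-b(z)$ is continuous by Lemma \ref{continuity}. By flowing each $z\in K$ for this amount of time we may assume that $z\in\W^u(r(z))$ for all $z\in K$. The distances $d^u(z,r(z))$ are then bounded on $K$, by Lemma \ref{continuity} and \eqref{level distance}. Thus for large $T$ and all $z\in K$, the points $f^{-T}z$ and $f^{-T}r(z)$ are closer in their unstable leaf than the injectivity radius of the unstable leaves for the smooth metric. The short geodesic joining them depends continuously on $z$. Applying $f^T$ to these geodesics gives the required homotopy.
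\end{proof}

The next proposition reflects the fact that $\tV$ has the homology of its leaf space, which is a $k$-manifold that may a priori be non-Hausdorff. Compare \cite{CM00} for the homology of such spaces. We argue directly in $\tV$.

\begin{prop}\label{top homology}
We have $H_j(\tV;\Z)=0$ for $j>k$. For every nonzero class in $H_k(\tV;\Z/2)$ there is a leaf $L$ such that the class has nonzero image in $H_k(\tV,\tV\setminus L;\Z/2)$.
\end{prop}

\begin{proof}
We use the following standard result \cite[Theorem VI.7.8]{Br93}. If $D$ is a $k$-manifold and $F\subset D$ is closed, then $H_j(D,D\setminus F)=0$ for $j>k$, and a class in $H_k(D,D\setminus F)$ vanishes if its image in $H_k(D,D\setminus\{q\})$ vanishes for every $q\in F$.

Any cycle is supported in a finite union $U_{p_1}\cup\dots\cup U_{p_m}$. Put $X_0=\emptyset$, $X_i=X_{i-1}\cup U_{p_i}$ and $D_i=\W^s(p_i)$. Since $X_{i-1}$ is open and is a union of leaves, excision and Lemma \ref{retraction} give
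\begin{equation}\label{excision}
H_j(X_i,X_{i-1})\cong H_j(U_{p_i},U_{p_i}\cap X_{i-1})\cong H_j(D_i,D_i\cap X_{i-1}).
\end{equation}
These groups vanish for $j>k$, and the first assertion follows by induction on $i$.

For the second assertion we use $\Z/2$ coefficients. If $L$ is the leaf through $q\in D_i$, then in the same way
\[
H_k(\tV,\tV\setminus L)\cong H_k(X_i,X_i\setminus L)\cong H_k(D_i,D_i\setminus\{q\}).
\]
For $q\notin X_{i-1}$ these isomorphisms are compatible with \eqref{excision}. Suppose that $\zeta\in H_k(X_i)$ has zero image in $H_k(\tV,\tV\setminus L)$ for every leaf $L$. By the quoted result its image in $H_k(X_i,X_{i-1})$ is zero. So $\zeta$ comes from a class in $H_k(X_{i-1})$, which has the same vanishing property. By induction $\zeta=0$.
\end{proof}

For the rest of this section $V\to M$ is a sphere bundle as in Theorem \ref{thm:general}. Then $\Gamma=\pi_1(M)$, and $\tV$ is an $S^{n-1}$-bundle over the universal cover $\tM$. We fix one fiber $S\subset\tV$.

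\begin{lem}\label{aspherical}
We have $\dim E^u=\dim E^s=n-1$, the manifold $\tM$ is contractible, and $[S]\neq 0$ in $H_{n-1}(\tV;\Z/2)$.
\end{lem}

\begin{proof}
The flow on $V$ has periodic orbits and the flow on $\tV$ has none, so $\Gamma$ is infinite. Thus $\tM$ is a noncompact $n$-manifold and $H_j(\tM)=0$ for $j\geq n$. The Gysin sequence
\[
H_{j+1}(\tM)\to H_{j+1-n}(\tM)\to H_j(\tV)
\]
shows that the second map is injective for $j\geq n-1$, with coefficients in $\Z$ or $\Z/2$. The case $j=n-1$ says that $[S]\neq 0$. Proposition \ref{top homology}, applied to the flow and to its time reversal, then gives $\dim E^s\geq n-1$ and $\dim E^u\geq n-1$. The sum of these dimensions is $2n-2$, so equality holds. Now $H_j(\tV;\Z)=0$ for $j\geq n$, and hence $H_i(\tM;\Z)=0$ for $i\geq 1$. Being simply connected and acyclic, $\tM$ is contractible.
\end{proof}

Each leaf $L$ is a closed connected submanifold of codimension $n-1$. We define its \emph{degree} to be the image of $[S]$ in
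\[
H_{n-1}(\tV,\tV\setminus L;\Z/2)\cong\Z/2.
\]
Equivalently, $\deg L$ is the parity of $\#(Z\cap L)$ for any small perturbation $Z$ of $S$ that is transverse to $L$. We call $L$ \emph{odd} if $\deg L=1$. All fibers are homologous. Therefore the degree is $\Gamma$-invariant, and an odd leaf meets every fiber. By Proposition \ref{top homology} and Lemma \ref{aspherical} there is at least one odd leaf.

It remains possible that distant parts of one leaf come close to each other in $\tV$. In that case a sequence of leaves would converge to a union of several leaves, so we study these limits. The closed subsets of $\tV$, including the empty set, form a compact metrizable space under local Hausdorff convergence. Let $\CC$ be the closure of the set of leaves in this space. It is compact and $\Gamma$-invariant.

\begin{lem}\label{limits}
The elements of $\CC$ have the following properties.
\begin{enumerate}
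\item Each $C\in\CC$ is a union of leaves. It meets each stable leaf in at most one point and each box in at most one plaque.
\item If a sequence of odd leaves converges to $C$, then $C$ contains an odd leaf.
\item Given a leaf $L$ and $C\in\CC$, there are $g_j\in\Gamma$ such that $g_jL$ converges to a set containing $C$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $C=\lim L_j$ with each $L_j$ a leaf. Holonomy transport shows that $C$ is a union of leaves. If $q,q'\in C\cap\W^s(p)$, then by using boxes around $q$ and $q'$ we find points of $L_j\cap\W^s(p)$ converging to $q$ and to $q'$. Since this intersection is at most one point, $q=q'$. This proves (1).

In particular $C$ is a closed submanifold. In a box around any point of $C$, the leaf $L_j$ eventually consists of a single plaque, and these plaques converge to the plaque of $C$ in the $C^1$ topology. Also $L_j$ eventually avoids any given compact set disjoint from $C$. Choose a perturbation $Z$ of $S$ transverse to $C$. For large $j$ it is transverse to $L_j$, and $\#(Z\cap L_j)=\#(Z\cap C)$. Hence $\deg L_j=\sum_{L'\subset C}\deg L'$, which proves (2).

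For (3), choose a finite $1/j$-dense subset $F_j$ of the intersection of $L_j$ with the ball of radius $j$ about a fixed point. Since $\Gamma L$ is dense, holonomy transport along paths joining the points of $F_j$ gives a translate $g_jL$ that passes within $1/j$ of all of them. Any convergent subsequence of $g_jL$ has the required property.
\end{proof}

\begin{prop}\label{no branching}
Every nonempty element of $\CC$ is a single odd leaf.
\end{prop}

\begin{proof}
Every odd leaf meets $S$, and $S$ is covered by finitely many boxes. By Lemma \ref{limits}(1) the number of odd leaves in an element of $\CC$ is therefore bounded. Let $m\geq 1$ be its maximum, and call an element of $\CC$ \emph{maximal} if it contains $m$ odd leaves.

Let $C$ be maximal, let $L\subset C$ be a leaf, and let $C'\in\CC$. Choose $g_j$ by Lemma \ref{limits}(3) so that the limit of $g_jL$ contains $C'$. After passing to a subsequence we may assume that $g_jC$ converges to some $C_\infty\in\CC$, and that $g_jL'$ converges for each odd leaf $L'\subset C$. The limits obtained from distinct leaves of $C$ are disjoint. Indeed, if two of them shared a point, then $g_jC$ would meet a box around that point in two plaques for large $j$. By Lemma \ref{limits}(2) we obtain the following conclusion:
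\begin{quote}
$C_\infty$ contains $C'$ and also, disjoint from $C'$, a separate odd leaf for each odd leaf of $C$ other than $L$.
\end{quote}

We apply this twice. First suppose that $L$ is not odd, and take $C'$ to be an odd leaf. Then $C_\infty$ contains $m+1$ odd leaves, which is impossible. Thus every maximal element consists of exactly $m$ leaves, all of them odd.

Next take $L$ to be odd and let $C'$ be any nonempty element of $\CC$. Each of the $m$ odd leaves of $C$ contributes a different odd leaf to $C_\infty$. So $C_\infty$ is maximal, and hence consists of exactly $m$ odd leaves. At least $m-1$ of them are disjoint from $C'$. It follows that $C'$ is a single odd leaf.
\end{proof}

\begin{prop}\label{leaf QI}
The relation $\mathcal R$ is closed. Every leaf $L$ meets every fiber, and the inclusions $(L,d^{cu})\to(\tV,d)$ are quasi-isometries with uniform constants.
\end{prop}

\begin{proof}
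Suppose that $x_j\to x$ and $y_j\to y$, with $x_j$ and $y_j$ in a leaf $L_j$. A subsequential limit of $L_j$ contains $x$ and $y$, and it is a single leaf by Proposition \ref{no branching}. Thus $\mathcal R$ is closed. Every leaf is odd by the same proposition, and so meets every fiber. In particular there is $R_0$ such that every leaf is $R_0$-dense in $\tV$.

The set of pairs in $\mathcal R$ at distance at most $2R_0+1$ is compact modulo $\Gamma$. By Lemma \ref{continuity}, $d^{cu}$ is bounded on this set by some constant $R_1$. Given $x,y\in L$, divide a geodesic of $\tV$ from $x$ to $y$ into at most $d(x,y)+1$ pieces of length at most $1$, and move each division point into $L$ by a distance at most $R_0$. This gives $d^{cu}(x,y)\leq R_1(d(x,y)+1)$. The inclusions are uniformly Lipschitz, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}, parts (1)--(3)]
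Part (1) is Lemma \ref{aspherical}. The projection $\tV\to\tM$ is a quasi-isometry, so part (2) follows from Proposition \ref{leaf QI} applied to the flow and to its time reversal. By the \v{S}varc--Milnor lemma $\Gamma$ is quasi-isometric to $\tV$, and hence to any leaf. By Corollary \ref{one plaque} and Proposition \ref{cone boundary} a leaf is Gromov hyperbolic, with boundary the one-point compactification of $\R^{n-1}$. Hyperbolicity and the homeomorphism type of the boundary are quasi-isometry invariants, which gives (3).
\end{proof}

\section{Construction of the Orbit Equivalence}\label{sec:equivalence}

We continue in the setting of Theorem \ref{thm:general}. Orbits are geodesics in their leaves, so by Proposition \ref{leaf QI} they are quasi-geodesics in $\tV$ with uniform constants. Their backward and forward endpoints define continuous $\Gamma$-equivariant maps $e^-,e^+:\tV\to\p\Gamma$. We write $\p^2\Gamma$ for the space of ordered pairs of distinct points of $\p\Gamma$.

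\begin{prop}\label{endpoint bundle}
The map $e=(e^-,e^+):\tV\to\p^2\Gamma$ is a principal $\R$-bundle whose fibers are the orbits of the flow.
\end{prop}

\begin{proof}
The inclusion of a leaf in $\tV$ induces a homeomorphism of Gromov boundaries. By Proposition \ref{cone boundary}, $e^-$ is therefore constant on each leaf, and
\begin{equation}\label{unstable chart}
e^+:\W^u(x)\to\p\Gamma\setminus\{e^-(x)\}
\end{equation}
is a homeomorphism for every $x$. By reversing time we see that $e^-$ maps $\W^s(x)$ homeomorphically onto $\p\Gamma\setminus\{e^+(x)\}$.

Let $\LL$ be the space of leaves with the quotient topology. The quotient map is open and $\mathcal R$ is closed, so $\LL$ is Hausdorff. It is compact and connected because it is the image of the fiber $S$. Each stable leaf embeds in $\LL$ as an open set. Hence the map $\LL\to\p\Gamma$ induced by $e^-$ is a local homeomorphism, and by compactness it is a covering. Since $\p\Gamma\cong S^{n-1}$ and $n\geq 3$, it is a homeomorphism. Together with \eqref{unstable chart} this shows that $e$ is onto and that its fibers are exactly the orbits.

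A sufficiently small disc $D$ transverse to the flow meets each orbit at most once. Indeed, two points of $D$ on one orbit lie in a single plaque of a small box. They then differ by a short flow time, because orbits are geodesics in their leaves, and so they coincide. By invariance of domain, $e|_D$ is a homeomorphism onto an open set. Likewise $(t,z)\mapsto f^tz$ is a homeomorphism from $\R\times D$ onto $e^{-1}(e(D))$. These maps are local trivializations.
\end{proof}

It remains to lift the identity of $\p^2\Gamma$ to an equivariant homeomorphism. We do this by the averaging procedure used in \cite{Gr00} and \cite{Gh84}.

\begin{proof}[Proof of Theorem \ref{thm:general}, part (4)]
Let $f_1^t$ and $f_2^t$ be the two flows, on $V_1$ and $V_2$. Use the given isomorphism to identify both fundamental groups with $\Gamma$, and let $e_i:\tV_i\to\p^2\Gamma$ be the two bundles.

On a small ball in $\tV_1$, compose $e_1$ with a local section of $e_2$, and extend the result equivariantly to the translates of the ball. The fibers of $e_2$ are affine lines, and $\Gamma$ acts on them by affine maps. We can therefore combine these local maps with a partition of unity lifted from $V_1$. This gives a continuous equivariant map $\varphi_0:\tV_1\to\tV_2$ with $e_2\circ\varphi_0=e_1$. Define $\tau$ by
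\[
\varphi_0(f_1^tx)=f_2^{\tau(t,x)}\varphi_0(x).
\]
Then $\tau$ is continuous and $\Gamma$-invariant, and $\tau(s+t,x)=\tau(t,x)+\tau(s,f_1^tx)$.

The map $\varphi_0$ is a quasi-isometry, since it is continuous and equivariant and both actions are proper and cocompact. Hence $|\tau(t,x)|\to\infty$ as $|t|\to\infty$, uniformly in $x$. Because the endpoints of corresponding orbits agree, $\tau(t,x)$ has the same sign as $t$ for large $|t|$. Fix $T>0$ with $\tau(T,x)>0$ for all $x$, and set
\[
\varphi(x)=f_2^{\sigma(x)}\varphi_0(x),\qquad\sigma(x)=\frac1T\int_0^T\tau(s,x)\,ds.
\]
Then $\varphi(f_1^tx)=f_2^{u(t)}\varphi_0(x)$, where
\[
u(t)=\frac1T\int_t^{t+T}\tau(s,x)\,ds,\qquad u'(t)=\frac1T\,\tau(T,f_1^tx)>0.
\]
Since $u(t)\to\pm\infty$ as $t\to\pm\infty$, the map $\varphi$ sends each orbit increasingly onto the orbit with the same endpoints. It is thus a continuous equivariant bijection. It descends to a continuous bijection $V_1\to V_2$ of compact manifolds, which is the desired orbit equivalence.
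\end{proof}

\section{Reeb Flows}\label{sec:reeb}

We now return to the cosphere bundle $V=S^*M$, with $n=\dim M\geq 3$. Let $\alpha$ be a contact form for the canonical contact structure $\xi$ whose Reeb flow is Anosov. This flow preserves the volume form $\alpha\wedge(d\alpha)^{n-1}$ and is therefore transitive. We must verify that it has subexponential homotopy classes. Replacing $\alpha$ by $-\alpha$ reverses time and does not affect this property. So we may identify $(V,\alpha)$ with the boundary of a fiberwise starshaped domain $D\subset T^*M$, equipped with the restriction of the Liouville form. Free homotopy classes of loops in $V$, $D$ and $M$ are in natural bijection. We write $\Lambda_cM$ for the space of loops in a class $c$, and $0$ for the trivial class.

Assume for now that $M$ is oriented. The tangent spaces of the fibers form an oriented Lagrangian subbundle $\mathcal V\subset\xi$, and a compatible complex structure identifies $\xi$ with $\mathcal V\otimes\mathbb C$. For a closed trajectory $\gamma$ let $\mu(\gamma)$ be its Conley--Zehnder index in a trivialization of $\xi$ that comes from a trivialization of $\mathcal V$ along $\gamma$. All closed trajectories are hyperbolic, and in particular nondegenerate. A closed trajectory is called \emph{good} if its index has the same parity as the index of the underlying simple orbit.

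We write $SH^c_*$, $SH^{+,c}_*$ and $SH^{S^1,+,c}_*$ for the symplectic homology of $D$ in the class $c$, its positive part, and its positive $S^1$-equivariant version, graded using the same trivializations. The next statement collects the known results that we need.

\begin{thm}\label{floer}
Let $M$ be closed and oriented, and let $D\subset T^*M$ be a fiberwise starshaped domain whose closed Reeb trajectories are nondegenerate.
\begin{enumerate}
\item \textup{(Viterbo's isomorphism \cite{AS06}, \cite{Ab15}.)} There is a local system $\mathcal G$ of infinite cyclic groups on $\Lambda_cM$ such that $SH^c_j(D;R)\cong H_j(\Lambda_cM;\mathcal G\otimes R)$ for $R=\Z/2$ and $R=\Q$.
\item \textup{(\cite{CFHW96}, \cite{BO09}.)} If $c\neq 0$ and $SH^c_j(D;\Z/2)\neq 0$, then there is a closed trajectory $\gamma$ in the class $c$ with $\mu(\gamma)\in\{j-1,j\}$.
\item \textup{(\cite{Vi99}.)} For $c\neq 0$ we have $SH^{+,c}_*=SH^c_*$. For $c=0$ there is an exact sequence
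\[
SH^0_j\to SH^{+,0}_j\to H_{j+n-1}(D,\p D)\cong H_{j-1}(M).
\]
\item \textup{(The Gysin sequence \cite{BO13}.)} There is an exact sequence
\[
SH^{+,c}_j\to SH^{S^1,+,c}_j\to SH^{S^1,+,c}_{j-2}.
\]
\item \textup{(\cite{Gu17}, \cite{GG20}.)} Over $\Q$, the group $SH^{S^1,+,c}_*$ is the homology of a complex with one generator of degree $\mu(\gamma)$ for each good closed trajectory $\gamma$ in the class $c$.
\end{enumerate}
\end{thm}

\begin{lem}\label{index zero}
If $M$ is oriented and the Reeb flow is Anosov, then $\mu(\gamma)=0$ for every closed trajectory $\gamma$.
\end{lem}

\begin{proof}
Since $\alpha$ is invariant, $E^u$ and $E^s$ are complementary Lagrangian subbundles of $\xi$. At each point choose a unitary map of $\xi$ taking $\mathcal V$ to $E^u$. The square of its determinant does not depend on the choice, and so defines a continuous map $V\to S^1$. Let $\mathfrak m:\pi_1(V)\to\Z$ be the induced homomorphism.

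Suppose that $E^u$ is orientable along $\gamma$. In a symplectic trivialization adapted to $E^u\oplus E^s$, the linearized flow is a path of block diagonal matrices. Such a path commutes with the antisymplectic involution $(q,p)\mapsto(q,-p)$, so its index equals its own negative and is zero. Changing the trivialization by a unitary loop changes the index by the winding number of the squared determinant. Thus $\mu(\gamma)=\mathfrak m(\gamma)$, after fixing the sign of $\mathfrak m$ once and for all. The same formula holds when $E^u$ is not orientable along $\gamma$, since it holds for the double of $\gamma$ and the index of a hyperbolic trajectory is multiplied by $2$ under doubling.

For each class $c\neq 0$, Theorem \ref{floer}(1) gives $SH^c_0(D;\Z/2)\cong H_0(\Lambda_cM;\Z/2)\neq 0$. By Theorem \ref{floer}(2) this implies that $\mathfrak m(c)\in\{-1,0\}$. A homomorphism to $\Z$ with bounded image is trivial, so $\mathfrak m=0$.
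\end{proof}

\begin{prop}\label{reeb count}
An Anosov Reeb flow on $S^*M$ has at most one closed trajectory in each free homotopy class if $M$ is orientable, and at most two otherwise.
\end{prop}

\begin{proof}
Suppose that $M$ is oriented, and use rational coefficients. By Lemma \ref{index zero} all closed trajectories are good, and the complex in Theorem \ref{floer}(5) is concentrated in degree $0$. Hence $SH^{S^1,+,c}_{-2}=0$, and the dimension of $SH^{S^1,+,c}_0$ is the number of closed trajectories in the class $c$. Parts (1), (3) and (4) of Theorem \ref{floer} now give surjections
\[
H_0(\Lambda_cM;\mathcal G\otimes\Q)\cong SH^c_0\to SH^{+,c}_0\to SH^{S^1,+,c}_0.
\]
The group on the left has dimension at most one because $\Lambda_cM$ is connected.

If $M$ is not orientable, we lift the flow to the cosphere bundle of its orientation cover. The doubles of the closed trajectories in a given class lift to distinct closed trajectories, and these lie in at most two free homotopy classes upstairs. The claim follows from the orientable case.
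\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:hyperbolic} and \ref{thm:equivalence}]
An Anosov Reeb flow on $S^*M$ is transitive, and it satisfies $P(T)\leq 2$ for all $T$ by Proposition \ref{reeb count}. Theorem \ref{thm:general} therefore applies. Its parts (1) and (3) give Theorem \ref{thm:hyperbolic}, and its part (4) gives the first assertion of Theorem \ref{thm:equivalence}. The second assertion follows because the geodesic flow of a negatively curved metric is itself an Anosov Reeb flow on $S^*M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
If $S^*M$ carries an Anosov Reeb flow, then $M$ is aspherical and $\pi_1(M)$ is an infinite hyperbolic group, so it contains no copy of $\Z^2$. By the geometrization theorem \cite{MT14}, $M$ admits a hyperbolic metric. Conversely, the geodesic flow of a hyperbolic metric is an Anosov Reeb flow. Uniqueness follows from Theorem \ref{thm:equivalence}.
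\end{proof}

\begin{thebibliography}{99}

\bibitem{AS06} A. Abbondandolo and M. Schwarz, \emph{On the Floer homology of cotangent bundles}, Comm. Pure Appl. Math. 59 (2006), 254--316. Corrigendum, ibid. 67 (2014), 670--691.

\bibitem{Ab15} M. Abouzaid, \emph{Symplectic cohomology and Viterbo's theorem}, in: Free loop spaces in geometry and topology, IRMA Lect. Math. Theor. Phys. 24, Eur. Math. Soc., 2015.

\bibitem{BF17} T. Barthelm\'e and S. Fenley, \emph{Counting periodic orbits of Anosov flows in free homotopy classes}, Comment. Math. Helv. 92 (2017), 641--714.

\bibitem{BM24} T. Barthelm\'e and K. Mann, \emph{Orbit equivalences of $\R$-covered Anosov flows and hyperbolic-like actions on the line}, with an appendix written jointly with J. Bowden, Geom. Topol. 28 (2024), 867--899.

\bibitem{BO09} F. Bourgeois and A. Oancea, \emph{Symplectic homology, autonomous Hamiltonians, and Morse--Bott moduli spaces}, Duke Math. J. 146 (2009), 71--174.

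\bibitem{BO13} F. Bourgeois and A. Oancea, \emph{The Gysin exact sequence for $S^1$-equivariant symplectic homology}, J. Topol. Anal. 5 (2013), 361--407.

\bibitem{Bo72} R. Bowen, \emph{Periodic orbits for hyperbolic flows}, Amer. J. Math. 94 (1972), 1--30.

\bibitem{Br93} G. Bredon, \emph{Topology and geometry}, Grad. Texts in Math. 139, Springer, 1993.

\bibitem{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Bu25} C. Butler, \emph{The Patterson--Sullivan construction and global leaf geometry for Anosov flows}, arXiv preprint, December 2025.

\bibitem{BS07} S. Buyalo and V. Schroeder, \emph{Elements of asymptotic geometry}, Eur. Math. Soc., 2007.

\bibitem{CFHW96} K. Cieliebak, A. Floer, H. Hofer and K. Wysocki, \emph{Applications of symplectic homology II: Stability of the action spectrum}, Math. Z. 223 (1996), 27--45.

\bibitem{CM00} M. Crainic and I. Moerdijk, \emph{A homology theory for \'etale groupoids}, J. Reine Angew. Math. 521 (2000), 25--46.

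\bibitem{FH19} T. Fisher and B. Hasselblatt, \emph{Hyperbolic flows}, Eur. Math. Soc., 2019.

\bibitem{Gh84} \'E. Ghys, \emph{Flots d'Anosov sur les $3$-vari\'et\'es fibr\'ees en cercles}, Ergodic Theory Dynam. Systems 4 (1984), 67--80.

\bibitem{GG20} V. Ginzburg and B. G\"urel, \emph{Lusternik--Schnirelmann theory and closed Reeb orbits}, Math. Z. 295 (2020), 515--582.

\bibitem{Gr00} M. Gromov, \emph{Three remarks on geodesic dynamics and fundamental group}, Enseign. Math. 46 (2000), 391--402.

\bibitem{Gu17} J. Gutt, \emph{The positive equivariant symplectic homology as an invariant for some contact manifolds}, J. Symplectic Geom. 15 (2017), 1019--1069.

\bibitem{Ha89} U. Hamenst\"adt, \emph{A new description of the Bowen--Margulis measure}, Ergodic Theory Dynam. Systems 9 (1989), 455--464.

\bibitem{Kl74} W. Klingenberg, \emph{Riemannian manifolds with geodesic flow of Anosov type}, Ann. of Math. 99 (1974), 1--13.

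\bibitem{MP12} L. Macarini and G. Paternain, \emph{Equivariant symplectic homology of Anosov contact structures}, Bull. Braz. Math. Soc. 43 (2012), 513--527.

\bibitem{Ma87} R. Ma\~n\'e, \emph{On a theorem of Klingenberg}, in: Dynamical systems and bifurcation theory, Pitman Res. Notes Math. 160, Longman, 1987, 319--345.

\bibitem{MT14} J. Morgan and G. Tian, \emph{The geometrization conjecture}, Clay Math. Monogr. 5, Amer. Math. Soc., 2014.

\bibitem{PP94} G. Paternain and M. Paternain, \emph{On Anosov energy levels of convex Hamiltonian systems}, Math. Z. 217 (1994), 367--376.

\bibitem{Ru94} R. Ruggiero, \emph{Expansive dynamics and hyperbolic geometry}, Bol. Soc. Brasil. Mat. 25 (1994), 139--172.

\bibitem{Vi99} C. Viterbo, \emph{Functors and computations in Floer homology with applications, I}, Geom. Funct. Anal. 9 (1999), 985--1033.

\end{thebibliography}

\end{document}
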